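\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sk}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\LARGE A critical phase for random operators\\[1mm] with $1/|x|$ hopping}\\[3mm]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We prove that the critical power-law random band matrix on $\Z$, perturbed by an arbitrarily weak Cauchy potential, has purely singular continuous spectrum. Its typical local density of states is bounded above and below by powers lying strictly between those of the extended and the localized phase. This establishes for this model the critical behavior predicted by Levitov and by Mirlin, Fyodorov, Dittes, Quezada, and Seligman. Eigenvalues are also absent without the Cauchy potential. In addition, we obtain purely singular continuous spectrum for an Anderson model with deterministic, translation invariant hopping. The proofs follow the random weights that arise when the resolvent is restricted to subsets of sites.
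\end{abstract}

\section{Models and Results}

\subsection{Motivation}

Consider a quantum particle on $\Z^d$ in a random potential, with hopping amplitudes of size $|x-y|^{-\alpha}$. By counting resonances, Anderson \cite{An} and Levitov \cite{Le} identified $\alpha=d$ as the border of localization. For $d=\alpha=1$, Mirlin, Fyodorov, Dittes, Quezada, and Seligman \cite{MFDQS} predicted that the system is critical at every coupling strength: its states are neither localized nor extended, but multifractal. Their power-law random band matrix has become a standard model of the Anderson transition; see \cite{EM}. In spectral terms, one expects singular continuous spectrum, and a local density of states that scales with a non-trivial power of the energy resolution. To our knowledge, neither statement has been proved. We obtain both in the presence of an arbitrarily weak Cauchy potential.

The guiding idea comes from reinforced processes. Disertori, Merkl, and Rolles \cite{DMR} showed that a vertex-reinforced jump process watched on a subset of the vertices is a mixture of processes of the same kind, whose random weights are a Schur complement. The pivot of a one-vertex elimination has an explicit law. This allowed them to carry power and logarithmic moments of the weights through many eliminations. We follow the same program for the weights $|G_{xy}|^2$ built from a resolvent $G$, with the Cauchy law in the role of their inverse Gaussian law. First moments confine the particle, logarithmic moments show that the spectrum is singular, and the restriction to two sites exposes the resonances that destroy eigenvalues.

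\subsection{Operators with critical hopping}

\begin{definition}[Models]
We consider $H=T+\diag(V)$ on $\ell^2(\Z)$, where the real symmetric matrix $T$ is of one of two types.
\begin{itemize}
\item[(G)] The entries $T_{xy}$, $x\le y$, are independent centered Gaussians. Their variances depend only on $y-x$ and satisfy, for some $0<\theta\le\Theta$,
\[
\theta(1+|x-y|)^{-2}\le \E[T_{xy}^2]\le\Theta(1+|x-y|)^{-2}.
\]
\item[(S)] $T_{xy}=\sin(q(x-y))/(x-y)$ for $x\ne y$ and $T_{xx}=0$, with a fixed $q\in(0,\pi)$.
\end{itemize}
The variables $V_x$ are i.i.d., independent of $T$, and have a bounded, continuous, strictly positive density $\varphi$. The potential is called Cauchy with scale $\lambda>0$ if $\varphi(v)=\lambda/(\pi(v^2+\lambda^2))$.
\end{definition}

With $\Theta=4$ in case (S), both types satisfy
\begin{equation}\label{eq:U}
\E[T_{xy}^2]\le\Theta(1+|x-y|)^{-2}.
\end{equation}
Almost surely, $H$ is essentially self-adjoint on the finitely supported vectors; see Lemma \ref{le:sa}. Let $\mu$ be the spectral measure of $\delta_0$. For $E\in\R$ and $\eta>0$, we set $G=(H-E-i\eta)^{-1}$ and
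\begin{equation}\label{eq:notation}
W_{xy}:=|G_{xy}|^2,\qquad \rho_x:=\im G_{xx},\qquad N_x:=\sum_yW_{xy}=\frac{\rho_x}{\eta}.
\end{equation}
We write $\rho_x(\eta)$ and $N_x(\eta)$ when the argument matters. Up to a factor $\pi$, $\rho_x$ is the local density of states at resolution $\eta$. Our main result is the following.

\begin{theorem}[Critical phase for Gaussian hopping]\label{thm:G}
Let $T$ be of type (G) and let $V$ be Cauchy with any scale $\lambda>0$.
\begin{enumerate}
\item Almost surely, the spectrum of $H$ is $\R$ and is purely singular continuous.
\item For every $E_0>0$ there are $c,\eta_0>0$ such that for $|E|\le E_0$ and $0<\eta\le\eta_0$,
\begin{equation}\label{eq:main}
\eta^{1-c}\le\exp\E[\log\rho_0]\le\eta^{c}.
\end{equation}
\item With the same $c$, almost surely, the restriction of $\mu$ to $[-E_0,E_0]$ is carried by a set of Hausdorff dimension at most $1-c$. Moreover, it vanishes on every Borel set of packing dimension less than $c$.
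\end{enumerate}
\end{theorem}

Singular continuous spectrum does not require randomness in the hopping.

\begin{theorem}[Deterministic hopping]\label{thm:S}
Let $T$ be of type (S) and let $V$ be Cauchy with any scale $\lambda>0$. Then, almost surely, the spectrum of $H$ is $\R$ and is purely singular continuous. The upper bound in \eqref{eq:main} and the bound on the Hausdorff dimension in Theorem \ref{thm:G} hold as well.
\end{theorem}

One half of these statements is true for general potentials.

\begin{theorem}[Absence of eigenvalues]\label{thm:pp}
Let $T$ be of type (G) or (S), and let $\varphi$ be any bounded, continuous, strictly positive density. Then, almost surely, $H$ has no eigenvalues.
\end{theorem}

This includes the purely Gaussian model of \cite{MFDQS} at every band width, because its diagonal can be split into two independent Gaussian parts.

\paragraph{Discussion.}
At typical energies, $\rho_0$ is of order $1$ in absolutely continuous spectrum and of order $\eta$ in pure point spectrum. The bounds \eqref{eq:main} exclude both by a power of $\eta$. On the other hand, the mean $\E[\rho_0]$ stays of order $1$ by Lemma \ref{le:blocks}. The polynomial gap between mean and typical value is the signature of multifractality.

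Three questions are not answered here. We do not exclude absolutely continuous spectrum without the Cauchy potential. We do not show that $\E[\log\rho_0]/\log\eta$ converges. Finally, our lower bound on the dimension concerns the packing dimension, not the Hausdorff dimension.

\paragraph{Comparison with previous work.}
For summable power-law hopping, localization at large disorder goes back to Aizenman and Molchanov \cite{AM}. Jiang and Shi \cite{JS} recently treated all disorder strengths in one dimension. Von Soosten and Warzel \cite{vSW1,vSW2} analyzed a hierarchical analogue of model (G) on both sides of its critical point. For nearest-neighbor hopping and uniform potentials, the preprints \cite{OA1,OA2} prove absolutely continuous spectrum at weak disorder in $d\ge3$ and pure point spectrum in $d=2$. None of these works treats a critical point. Singular continuous spectrum is known for decaying random potentials \cite{KLS}, which are not stationary, and it is proposed in \cite{AZ} for a high-dimensional orbital model. We know of no earlier proof of it for a translation invariant hopping on $\Z^d$ with an i.i.d.\ potential.

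\paragraph{Origin of the tools.}
Averaging over Cauchy potentials is due to Lloyd \cite{Ll}. Reading a damping term as a probe of a classical network goes back to B\"uttiker \cite{Bu}. Sabot \cite{Sa} derived an infinitesimal version of \eqref{eq:recW} and pointed out its similarity with the reinforced model. The monotonicity behind Lemma \ref{le:dirichlet} is not new: it is the Cauchy case of the single-port comparison in \cite{OA2}, and it parallels Poudevigne's comparison of reinforced processes with electrical networks \cite{Po}. We include its short proof. The second moment bound in Lemma \ref{le:blocks} uses an argument from \cite{CGK}. Section \ref{sec:spectral} builds on the criterion of Simon and Wolff \cite{SW}, and on the resonance method and zero-one law of Aizenman and Warzel \cite{AW16}. The resolvent of the sine kernel has the integrable structure found in \cite{IIKS}.

\paragraph{How this paper is organized.}
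Section \ref{sec:mixture} describes restrictions of the resolvent and derives the recursion for the weights. The two bounds in \eqref{eq:main} are proved in Section \ref{sec:ldos}. Section \ref{sec:spectral} contains the proof of Theorem \ref{thm:pp} and completes the proofs of Theorems \ref{thm:G} and \ref{thm:S}. Appendix \ref{sec:facts} supplies the operator theory that we need. In Sections \ref{sec:mixture} and \ref{sec:ldos}, constants depend only on $\theta$, $\Theta$, $\lambda$, and $E_0$.

\section{Restriction as a mixture}\label{sec:mixture}

\subsection{Recursion for the weights}

Let $\Lambda$ be finite and let $T\in\R^{\Lambda\times\Lambda}$ be symmetric. Take $\zeta\in\mathbb C^\Lambda$ with dampings $\eta_x:=-\im\zeta_x>0$. The matrix $G=(T+\diag\zeta)^{-1}$ is complex symmetric. We define $W_{xy}$ and $\rho_x$ as in \eqref{eq:notation}. The identity $\im G=G^*\diag(\eta_x)G$ gives
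\begin{equation}\label{eq:ward}
\rho_x=\sum_y\eta_yW_{xy}.
\end{equation}
For a partition $\Lambda=I\cup J$, the Schur complement formula reads
\begin{equation}\label{eq:schur}
G_{JJ}=(T^J+\diag\zeta_J)^{-1},\qquad
T^J:=T_{JJ}-T_{JI}([T+\diag\zeta]_{II})^{-1}T_{IJ}.
\end{equation}
The effective hopping $T^J$ depends on $\zeta_I$ only. For an independent potential, the restriction to $J$ is therefore a mixture of resolvents of the same form with a random complex hopping. This is the counterpart of \cite[Theorem 1.2]{DMR}.

For $J=\{x\}$, block inversion gives
\begin{equation}\label{eq:rankone}
G=G^{(x)}+G_{xx}\,\psi\psi^{\top},\qquad \psi:=G\delta_x/G_{xx},
\end{equation}
where $G^{(x)}$, $\psi$, and $1/G_{xx}-\zeta_x$ do not depend on $\zeta_x$. We abbreviate
\[
\gamma:=-\im(1/G_{xx})=\rho_x/W_{xx}\ge\eta_x .
\]
As $\re\zeta_x$ varies, $G_{xx}$ moves on a circle of diameter $1/\gamma$.

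By the resolvent identity, \eqref{eq:rankone} also describes how the resolvent of the infinite operator $H$ depends on $V_x$. Likewise, for finite $J$, adding to $H$ a real symmetric matrix supported in $J\times J$ adds the same matrix to $(G_{JJ})^{-1}$.

Let $\xi$ be Cauchy with scale $1$. If $h$ is bounded and holomorphic on the closed lower half-plane, then the Poisson formula gives
\begin{equation}\label{eq:mean}
\E[h(\varepsilon\xi)]=h(-i\varepsilon),\qquad\varepsilon>0.
\end{equation}
Our elementary step exchanges some damping at one site for Cauchy disorder. The resulting formulas correspond to \cite[Lemmas 1.7 and 3.3]{DMR}.

\begin{lemma}[One step for the weights]\label{le:step}
Let $x\in\Lambda$ and $0<\varepsilon<\eta_x$. Replace $\zeta_x$ by $\zeta_x+\varepsilon\xi+i\varepsilon$, and mark the new quantities with a prime. For all $a,b\in\Lambda$, one has
\begin{align}
\E[W'_{ab}]&=W_{ab}+\frac{\varepsilon W_{ax}W_{xb}}{\rho_x-\varepsilon W_{xx}},\label{eq:recW}\\
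\E[\log\rho'_a]&\le\log\rho_a-\varepsilon Q_{ax},\qquad
Q_{ax}:=\frac{W_{ax}^2}{4\rho_a(\rho_a\rho_x+W_{ax})}.\label{eq:reclog}
\end{align}
\end{lemma}

For the conductances $\eta_a\eta_bW_{ab}$, the limit $\varepsilon\uparrow\eta_x$ of \eqref{eq:recW} is the star-mesh transformation that removes $x$ from the network.

\begin{proof}
Let $g=G_{xx}$ and $\Delta=G'_{xx}-g$. By \eqref{eq:mean}, $\E[\Delta]=\E[\Delta^2]=0$. Since $\im G'_{xx}=(\gamma-\varepsilon)|G'_{xx}|^2$ and $\im g=\gamma|g|^2$, it follows that
\[
\E[|\Delta|^2]=\frac{\im g}{\gamma-\varepsilon}-|g|^2=\frac{\varepsilon|g|^2}{\gamma-\varepsilon}.
\]
By \eqref{eq:rankone}, $G'_{ab}=G_{ab}+\Delta\psi_a\psi_b$. Now \eqref{eq:recW} follows from $W_{ax}=|g\psi_a|^2$ and $\rho_x=\gamma|g|^2$.

Next, the ratio $r=\rho'_a/\rho_a=1+\im(\Delta\psi_a^2)/\rho_a$ has mean $1$. Because $\E[\Delta^2]=0$, its variance is $|\psi_a|^4\E[|\Delta|^2]/(2\rho_a^2)$. The variable $G'_{xx}$ lies on a circle of diameter $1/(\gamma-\varepsilon)$, and its mean $g$ lies in the corresponding disc. Hence $r\le1+|\psi_a|^2/((\gamma-\varepsilon)\rho_a)$. The elementary inequality
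\[
\log r\le r-1-\frac{(r-1)^2}{2\max\{1,r\}},\qquad r>0,
\]
yields
\[
\E[\log r]\le-\frac{\varepsilon|\psi_a|^4|g|^2}{4\rho_a((\gamma-\varepsilon)\rho_a+|\psi_a|^2)}\le-\varepsilon Q_{ax}.\qedhere
\]
\end{proof}

From now on, we take $\zeta_x=V_x-E-i\eta$ with a Cauchy potential of scale $\lambda$. This state is reached from $\zeta\equiv-E-i(\lambda+\eta)$ by one step with $\varepsilon=\lambda$ at every site.

\begin{lemma}[Comparison of Dirichlet forms]\label{le:dirichlet}
For deterministic $T$ and every $f:\Lambda\to\R$,
\[
\eta^2\sum_{a,b}\E[W_{ab}](f_a-f_b)^2\le\lambda^{-2}\sum_{a,b}T_{ab}^2(f_a-f_b)^2 .
\]
\end{lemma}

\begin{proof}
Consider $\mathcal E=\sum_{a,b}\eta_a\eta_bW_{ab}(f_a-f_b)^2$ during one step at $x$. We may assume $f_x=0$. Put $w_a=\eta'_aW_{ax}$. By \eqref{eq:ward}, the denominator in \eqref{eq:recW} equals $\sum_aw_a$. Thus,
\[
\E[\mathcal E']-\mathcal E=-2\varepsilon\sum_aw_af_a^2+\varepsilon\,\frac{\sum_{a,b}w_aw_b(f_a-f_b)^2}{\sum_aw_a}
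=-2\varepsilon\,\frac{(\sum_aw_af_a)^2}{\sum_aw_a}\le0 .
\]
So the final mean of $\mathcal E$ is at most its initial value $\kappa^2\|[f,G^0]\|_{\rm HS}^2$, where $\kappa=\lambda+\eta$ and $G^0=(T-E-i\kappa)^{-1}$. The claim follows from $[f,G^0]=-G^0[f,T]G^0$ and $\|G^0\|\le1/\kappa$.
\end{proof}

\subsection{Application to blocks}

For an integer $\ell\ge1$, consider the integer intervals $A=[-\ell,\ell]$ and $B=[-2\ell,2\ell]$. For a set $D$ of sites, define
\[
p_a(D):=\frac1{N_a}\sum_{y\in D}W_{ay},\qquad Y:=\frac1{|B|}\sum_{x\in B}G_{xx}.
\]
By \eqref{eq:rankone}, the probability distribution $p_a$ does not depend on $V_a$. The next lemma shows that, on average, a fixed part of it stays within a distance of order $1/\eta$. Translation invariance is not assumed.

\begin{lemma}[Estimates on blocks of length $1/\eta$]\label{le:blocks}
There are constants $m,c_0,C_0>0$ and $M_0\ge1$ with the following property. Let $|E|\le E_0$, $0<\eta\le1$, and $\ell=\lceil M_0/\eta\rceil$. Let $\Lambda\supseteq B$ be a finite subset of $\Z$, and let $T$ be a random real symmetric matrix on $\Lambda$ that is independent of $V$ and satisfies \eqref{eq:U}. Then $m\le\E[\rho_x]\le1/\lambda$ for all $x\in\Lambda$, and
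\begin{equation}\label{eq:blocks}
\frac1{|A|}\sum_{a\in A}\E[p_a(B)]\ge c_0,\quad
\frac1{|A|}\sum_{a\in A}\E[p_a(B)\im Y]\ge c_0,\quad
\E[|Y|^2]\le C_0^2 .
\end{equation}
The last bound remains true when $\eta$ is increased with $B$ fixed. The constants can be chosen uniformly for $\lambda$ in compact subsets of $(0,\infty)$.
\end{lemma}

\begin{proof}
Let $\bar\rho_a$ be the average of $\rho_a$ over $V_a$. By \eqref{eq:mean}, this average replaces $V_a$ by $-i\lambda$, so $\bar\rho_a\le1/\lambda$. Averaging over all of $V$ replaces $G$ by $G^0$. Two applications of Jensen's inequality give
\[
\E[\rho_x]\ge\frac{\kappa}{\E[\|(T-E)\delta_x\|^2]+\kappa^2}\ge m:=\frac{\lambda}{2E_0^2+6\Theta+(\lambda+1)^2}.
\]
We choose $M_0=\max\{1,\,2/m,\,16\Theta/(\lambda^2m)\}$.

Apply Lemma \ref{le:dirichlet}, conditionally on $T$, to $f_x=\min\{1,(2-|x|/\ell)_+\}$. For a fixed difference $n=b-a$, at most $8\ell$ values of $a$ have $f_a\ne f_b$. Hence
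\[
\sum_{a,b}\E[T_{ab}^2](f_a-f_b)^2\le8\ell\,\Theta\sum_{n\ne0}\min\{n^{-2},\ell^{-2}\}\le32\,\Theta .
\]
Since $f=1$ on $A$ and $f=0$ outside $B$, we obtain $\eta\sum_{a\in A}\E[\rho_ap_a(B^c)]\le16\Theta/\lambda^2$. By the choice of $M_0$,
\[
X:=\frac1{|A|}\sum_{a\in A}\rho_ap_a(B)\qquad\text{satisfies}\qquad\E[X]\ge m/2 .
\]
The first bound in \eqref{eq:blocks} follows from
\[
\E[p_a(B)]\ge\lambda\E[\bar\rho_ap_a(B)]=\lambda\E[\rho_ap_a(B)].
\]

In \eqref{eq:rankone} with $x=a$, one has $\|\psi\|^2=\gamma/\eta$. Therefore a change of $V_a$ alters $Y$ by at most $\delta:=1/(\eta|B|)\le m/8$. Let $Y_a\ge0$ be the infimum of $\im Y$ over all values of $V_a$. Then $Y_a\le\im Y\le Y_a+\delta$, and
\[
\E[p_a(B)\im Y]\ge\lambda\E[\bar\rho_ap_a(B)Y_a]\ge\lambda\E[\rho_ap_a(B)(\im Y-\delta)].
\]
We average this over $a\in A$ and use $\im Y\ge X/2$. The result is at least
\[
\lambda\E[X]\bigl(\E[X]/2-\delta\bigr)\ge\lambda m^2/16,
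\]
which proves the second bound.

In the same way,
\[
\E[(\im Y)^2]\le\frac1{|B|}\sum_{a\in B}\E[\bar\rho_a(Y_a+\delta)]\le\lambda^{-1}(\lambda^{-1}+\delta).
\]
Applying \eqref{eq:mean} at each site to $Y^2$ gives $|\E[Y^2]|\le\lambda^{-2}$. The third bound now follows from $|Y|^2=2(\im Y)^2+\re(Y^2)$. For this bound we only used that $\delta$ is bounded, and $\delta$ decreases when $\eta$ increases.
\end{proof}

\section{Proofs for the local density of states}\label{sec:ldos}

Throughout this section, $V$ is Cauchy and $|E|\le E_0$. We work with the restriction of $H$ to a large finite interval $\Lambda$ and then let $\Lambda\uparrow\Z$. By Lemma \ref{le:sa}, the quantities $\rho_x$, $N_x$, and $p_x(D)$ converge almost surely. In finite and in infinite volume, Jensen's inequality gives
\begin{equation}\label{eq:apriori}
\frac{\eta}{\|(H-E)\delta_x\|^2+\eta^2}\le\rho_x\le\frac1\eta .
\end{equation}
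The logarithm of the left-hand side is integrable, so $\E[\log\rho_x]$ converges as well.

\subsection{Upper bound}

\begin{lemma}[Decay of the typical value]\label{le:upper}
For both types (G) and (S), there are $c_1,C_1>0$ such that $\E[\log\rho_0]\le C_1-c_1\log(1/\eta)$ for all $\eta\le t_1:=\min\{1,\lambda/2\}$.
\end{lemma}

\begin{proof}
For $t\in[\eta,t_1]$, consider the system on $\Lambda$ with damping $t$ and a Cauchy potential of scale $\lambda+\eta-t\in[\lambda/2,\lambda]$. Let $h(t)$ be its value of $\E[\log\rho_0]$. We need to bound $h(\eta)$, and we know that $h(t_1)\le\log(1/t_1)$.

Scales of independent Cauchy variables add. Hence the passage from $t$ to $t-\varepsilon$ consists of one step of Lemma \ref{le:step} at each site. By \eqref{eq:reclog}, $h$ is non-decreasing. As $\varepsilon\downarrow0$, each of the finitely many intermediate states converges to the state at $t$. Fatou's lemma therefore gives
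\[
h'(t)\ge\sum_{x\in\Lambda}\E[Q_{0x}]
\]
wherever $h$ is differentiable.

Let $\ell_t=\lceil M_0/t\rceil$ and $D_t=[-3\ell_t,3\ell_t]$, and take $\Lambda\supseteq D_\eta$. We have $\sum_{x\in D_t}W_{0x}=\rho_0p_0(D_t)/t$. By the Cauchy--Schwarz inequality,
\[
\sum_{x\in D_t}Q_{0x}\ge\frac{(\sum_{x\in D_t}W_{0x})^2}{4\rho_0\sum_{x\in D_t}(\rho_0\rho_x+W_{0x})}
\ge\frac{p_0(D_t)^2}{4t\,(1+t\sum_{x\in D_t}\rho_x)} .
\]
A second application, now to the expectation, and the monotonicity of $h$ yield
\[
h(t_1)-h(\eta)\ge\int_\eta^{t_1}\frac{\E[p_0(D_t)]^2}{4t\,(1+2t|D_t|/\lambda)}\,dt .
\]
Now let $\Lambda\uparrow\Z$. In the limit, translation invariance and the first bound in \eqref{eq:blocks} give $\E[p_0(D_t)]\ge c_0$. Since $t|D_t|\le6M_0+7$, the claim follows.
\end{proof}

\subsection{Lower bound}

The function $N_a(\eta)$ increases as $\eta$ decreases. We show that its logarithm gains a fixed amount on every scale. The gain comes from the Gaussian couplings between sites at a distance of order $1/\eta$.

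\begin{lemma}[Induction step for the norm of a column]\label{le:lower}
For type (G), there are $K\ge2$ and $c_2>0$ such that for all $\eta\le1$,
\[
\E[\log N_0(\eta)]\ge\E[\log N_0(K\eta)]+c_2 .
\]
\end{lemma}

\begin{proof}
Take $A$ and $B$ as in Lemma \ref{le:blocks}, and put $M=\eta|B|\in[4M_0,4M_0+5]$. Let $Z$ be a symmetric Gaussian matrix supported in $B\times B$, with independent centered entries of variance $1$ above the diagonal and $2$ on it. Set $s_0=\theta/(2|B|^2)$. By the lower bound on the variances, we may write $T=T'+\sqrt{s_0}\,Z$, where $T'$ is centered Gaussian and independent of $Z$.

Every matrix $T'+\sqrt s\,Z$ with $0\le s\le s_0$ satisfies \eqref{eq:U}, so Lemma \ref{le:blocks} applies to it. For the system on $\Lambda$ with this hopping, define
\[
\Psi_a:=\log\frac{N_a(\eta)}{N_a(K\eta)}\in[0,2\log K],\qquad
\bar\Psi(s):=\frac1{|A|}\sum_{a\in A}\E[\Psi_a].
\]
The constant $K\ge2$ will be chosen below.

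The function $\Psi_a$ has bounded first and second derivatives in the matrix entries. Gaussian integration by parts gives $\frac{d}{ds}\E[\Psi_a]=\E[\mathcal D\Psi_a]$. Here $\mathcal D\Phi(H)$ is the coefficient of $\varepsilon^2$ in $\Phi(H+\varepsilon Z)$, averaged over a fresh copy of $Z$. We denote that average by $\E_Z$. With $u=G\delta_a$, the resolvent expansion yields
\[
\mathcal D\log N_a=\frac{\E_Z\|GZu\|^2+2\re\E_Z\sk{u,GZGZu}}{N_a}-\frac{2\,\E_Z(\re\sk{u,GZu})^2}{N_a^2}.
\]

Let $\Pi$ be the projection onto $\ell^2(B)$. For every matrix $R$ and all vectors $v,w$,
\[
\E_Z[ZRZ]=\operatorname{Tr}(\Pi R)\,\Pi+\Pi R^{\top}\Pi,\qquad \E_Z|\sk{v,Zw}|^2\le2\|v\|^2\|w\|^2 .
\]
Put $F_a=\eta^2\|Gu\|^2/N_a\in[0,1]$. Using $\|G^*u\|=\|Gu\|$, $\|G\|\le1/\eta$, and $G^*G=\im G/\eta$, we obtain
\begin{align*}
0\le\eta^2\,\E_Z\|GZu\|^2/N_a-Mp_a(B)\im Y&\le1,\\
\eta^2\,|\E_Z\sk{u,GZGZu}|/N_a&\le(M|Y|+1)\sqrt{F_a},\\
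\eta^2\,\E_Z|\sk{u,GZu}|^2/N_a^2&\le2F_a .
\end{align*}
These bounds, and the same bounds with $K\eta$ in place of $\eta$, imply
\begin{align}
\eta^2\,\mathcal D\log N_a(\eta)&\ge Mp_a(B)\im Y-(2M|Y|+6)\sqrt{F_a},\label{eq:Dlow}\\
\eta^2\,\mathcal D\log N_a(K\eta)&\le3M|Y(K\eta)|/K+3/K^2 .\label{eq:Dup}
\end{align}

Next, we control $F_a$ by $\Psi_a$. Let $\nu$ be the spectral measure of $H-E$ for the unit vector $u/\|u\|$. Then
\[
\Psi_a\ge1-e^{-\Psi_a}=\int\frac{(K^2-1)\eta^2}{x^2+K^2\eta^2}\,\nu(dx)\ge\frac34\int\frac{\eta^2}{x^2+\eta^2}\,\nu(dx)=\frac34F_a .
\]
Subtract \eqref{eq:Dup} from \eqref{eq:Dlow}, take expectations, and average over $a\in A$. By \eqref{eq:blocks} and the Cauchy--Schwarz inequality,
\[
\eta^2\,\bar\Psi'(s)\ge Mc_0-\frac{3MC_0}{K}-\frac3{K^2}-(2MC_0+6)\sqrt{\tfrac43\bar\Psi(s)} .
\]
Fix $K$ so large that $3C_0/K+3/K^2\le c_0/2$. Since $M\ge1$, there is a constant $\Psi_*>0$ such that $\bar\Psi'(s)\ge c_0/(4\eta^2)$ whenever $\bar\Psi(s)\le\Psi_*$. As $\bar\Psi(0)\ge0$ and $s_0/\eta^2=\theta/(2M^2)$, we conclude
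\[
\bar\Psi(s_0)\ge c_2:=\min\Bigl\{\Psi_*,\ \frac{c_0\theta}{8(4M_0+5)^2}\Bigr\}.
\]
At $s=s_0$, the hopping is $T$. Letting $\Lambda\uparrow\Z$ and using translation invariance proves the lemma.
\end{proof}

\begin{proof}[Proof of the bounds \eqref{eq:main}]
Iterating Lemma \ref{le:lower} gives
\[
\E[\log N_0(\eta)]\ge c_2\lfloor\log_K(1/\eta)\rfloor+\E[\log N_0(1)].
\]
By \eqref{eq:apriori}, the last term is bounded below uniformly in $|E|\le E_0$. Since $\rho_0=\eta N_0$, this proves the lower bound for type (G). The upper bound, for both types, is Lemma \ref{le:upper}. The additive constants are absorbed by taking $c$ and $\eta_0$ small.
\end{proof}

\section{Proofs for the spectral type}\label{sec:spectral}

In this section, we work in infinite volume. The density $\varphi$ is general unless stated otherwise.

The entry $G_{01}$ is the Borel transform of a signed measure with first moment $T_{01}$, and $T_{01}\neq0$ almost surely. Hence Fact \ref{fact:borel} and Fubini's theorem show that Lebesgue-almost every $E$ is \emph{regular} in the following sense: almost surely, all limits $G^+_{xy}:=\lim_{\eta\downarrow0}G_{xy}$ exist and are finite, and $G^+_{xx}\ne0\ne G^+_{x,x+1}$ for all $x$. We set $N_x^+=\lim_{\eta\downarrow0}N_x\in(0,\infty]$ and
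\[
\underline\beta_x:=\liminf_{\eta\downarrow0}\frac{\log N_x(\eta)}{\log(1/\eta)},\qquad
\overline\beta_x:=\limsup_{\eta\downarrow0}\frac{\log N_x(\eta)}{\log(1/\eta)}.
\]
Both exponents lie in $[0,2]$. By monotonicity of $N_x$, they can be computed along $\eta=2^{-k}$.

\subsection{A zero-one law}

\begin{lemma}[Independence of the site]\label{le:01}
At a regular energy, $\Pp(N_0^+<\infty)\in\{0,1\}$, and $\underline\beta_0$ and $\overline\beta_0$ are almost surely constant.
\end{lemma}

\begin{proof}
Apply \eqref{eq:rankone} with $x=1$. Put $w=1/G_{11}$ and $b=\sk{\psi,G^{(1)}\delta_0}/\|\psi\|^2$. Then $b$, $\psi$, and $w-V_1$ do not depend on $V_1$. Projecting $G\delta_0$ onto $\psi=wG\delta_1$ gives
\[
\sqrt{N_0}\ge|bw+\psi_0|\sqrt{N_1}.
\]
Let $0<\varepsilon\le\frac12$ and $\Xi=|\psi_0|/(1+|w|)=|G_{01}|/(1+|G_{11}|)$. If $|bw+\psi_0|<\varepsilon\Xi$, then $|bw|\ge|\psi_0|/2>0$, and hence $|w+\psi_0/b|<2\varepsilon$. This confines $V_1$ to an interval of length $4\varepsilon$. Therefore, for every $\eta$,
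\begin{equation}\label{eq:ratio}
\Pp(N_0<\varepsilon^2\Xi^2N_1)\le4\varepsilon\|\varphi\|_\infty .
\end{equation}
As $\eta\downarrow0$, $\Xi$ converges almost surely to a positive limit. Letting first $\eta$ and then $\varepsilon$ tend to $0$ gives $\Pp(N_0^+<\infty=N_1^+)=0$. Taking $\eta=2^{-k}$ and $\varepsilon=k^{-2}$ in \eqref{eq:ratio}, the Borel--Cantelli lemma gives $\underline\beta_0\ge\underline\beta_1$ and $\overline\beta_0\ge\overline\beta_1$ almost surely.

The quantities at $0$ and at $1$ have the same law, so these almost sure inequalities are equalities. Thus the event and the two exponents are shift invariant, and the lemma follows from ergodicity.
\end{proof}

\subsection{Restriction to two sites}

For $y\ge1$ and $J=\{0,y\}$, write the restriction \eqref{eq:schur} as
\[
G_{JJ}=(\diag(V_0,V_y)-\Sigma)^{-1}.
\]
The complex symmetric matrix $\Sigma$ does not depend on $V_0$ and $V_y$. For $K\ge1$, consider the event
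\[
\mathcal G_{y,\eta}:=\Bigl\{\|\Sigma\|\le K,\ \ \|\im\Sigma\|\le K\eta,\ \ |\Sigma_{0y}|\ge\frac1{Ky}\Bigr\}.
\]

\begin{lemma}[Contribution of a resonant pair]\label{le:pair}
There is $c_K>0$, depending only on $K$ and $\varphi$, such that for every $y\ge1$ and $\eta\le1/(2K^2y)$,
\[
\eta\,\E[W_{0y}]\ge\frac{c_K}{y}\,\Pp(\mathcal G_{y,\eta}).
\]
\end{lemma}

\begin{proof}
Condition on everything except $V_0$ and $V_y$, and assume that $\mathcal G_{y,\eta}$ holds. Then $r=|\re\Sigma_{0y}|$ satisfies $K\eta\le1/(2Ky)\le r\le K$. Put $v=V_0-\re\Sigma_{00}$ and $w=V_y-\re\Sigma_{yy}$. The region
\[
r\le v\le2r,\qquad|w-r^2/v|\le\eta
\]
has area $2r\eta$. On it, $|w|\le2r$ and $|V_0|,|V_y|\le3K$. Moreover,
\[
|\det(\diag(V_0,V_y)-\Sigma)|\le|vw-r^2|+K\eta(|v|+|w|+2r)+2K^2\eta^2\le10Kr\eta .
\]
Since $G_{0y}$ is $\Sigma_{0y}$ divided by this determinant, $|G_{0y}|\ge1/(10K\eta)$ on the region. Hence the conditional mean of $\eta W_{0y}$ is at least
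\[
\frac{r}{50K^2}\min_{[-3K,3K]}\varphi^2 .
\]
The claim follows from $r\ge1/(2Ky)$.
\end{proof}

It remains to show that the effective hopping $\Sigma_{0y}$ cannot be screened to a size much smaller than $1/y$.

\begin{lemma}[The effective hopping is not screened]\label{le:screen}
Assume that $E$ is regular and $N_0^+<\infty$ almost surely. Then there are $K$ and a set $\mathcal Y\subseteq\mathbb N$ with $\sum_{y\in\mathcal Y}1/y=\infty$ such that
\[
\liminf_{\eta\downarrow0}\Pp(\mathcal G_{y,\eta})\ge\tfrac1{16}\qquad\text{for all }y\in\mathcal Y.
\]
\end{lemma}

\begin{proof}
Let $\mathcal B_y$ be the event that $|G^+_{0y}|\le1/(2L)$ and that
\[
|V_x|\le L,\qquad N_x^+\le L,\qquad|G^+_{xx}|\ge1/L\qquad\text{for }x\in\{0,y\}.
\]
Since $\sum_y|G^+_{0y}|^2\le N_0^+$, we have $G^+_{0y}\to0$ almost surely. By stationarity, we can fix $L$ such that $\Pp(\mathcal B_y)\ge\frac{15}{16}$ for all large $y$.

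On $\mathcal B_y$, one has $\|(G_{JJ})^{-1}\|\le3L$ for all small $\eta$. For these $\eta$, it follows that $\|\Sigma\|\le4L$ and
\[
\|\im\Sigma\|\le\|(G_{JJ})^{-1}\|^2(\rho_0+\rho_y)\le18L^3\eta,\qquad
|\Sigma_{0y}|=\frac{|G_{0y}|}{|\det G_{JJ}|}\ge\frac{|G_{0y}|}{L}.
\]
In the last step, we used $|\det G_{JJ}|\le\sqrt{N_0N_y}$. Thus, for large $K$, the first two conditions in $\mathcal G_{y,\eta}$ hold on $\mathcal B_y$ for small $\eta$. We treat the third condition separately for the two types.

For type (G), the variable $\Sigma_{0y}+T_{0y}$ is independent of $T_{0y}$. The latter is Gaussian with standard deviation at least $\sqrt\theta/(2y)$. For large $K$, the third condition therefore has probability at least $\frac12$, uniformly in $y$ and $\eta$. So $\mathcal Y$ may consist of all large $y$.

For type (S), let $X$ be multiplication by $x$. In finite volume, $[X,G]=-G[X,T]G$, and $[X,T]_{xx'}=\sin(qx-qx')$ has rank at most two. Hence the antisymmetric matrix with entries $(x-x')G_{xx'}$ has rank at most two, and its $4\times4$ principal Pfaffians vanish. This property survives the limits $\Lambda\uparrow\Z$ and $\eta\downarrow0$. With $\Omega_{xx'}=(x-x')G^+_{xx'}$, we obtain for $y\ge2$
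\[
\Omega_{01}\Omega_{y,y+1}=\Omega_{0y}\Omega_{1,y+1}-\Omega_{0,y+1}\Omega_{1y}.
\]
The two factors on the left have the same law and are almost surely non-zero. So there is $\varepsilon>0$, independent of $y$, such that the left-hand side has modulus at least $2\varepsilon^2$ with probability at least $\frac12$. In that case, one of the four factors on the right has modulus at least $\varepsilon$.

By stationarity, some $y'\in\{y-1,y,y+1\}$ satisfies $\Pp(|G^+_{0y'}|\ge\varepsilon/y')\ge\frac18$. Let $\mathcal Y$ consist of the large $y'$ with this property. It meets every block of three large consecutive integers. Intersecting with $\mathcal B_{y'}$ and taking $K\ge2L/\varepsilon$ proves the claim.
\end{proof}

In the remaining proofs, we use the restriction to the origin. Define
\[
\Sigma_0(z):=V_0-\frac1{\sk{\delta_0,(H-z)^{-1}\delta_0}},\qquad\gamma:=\im\Sigma_0(E+i\eta).
\]
The function $\Sigma_0$ maps the upper half-plane holomorphically into itself and does not depend on $V_0$. We have
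\begin{equation}\label{eq:gamma}
\frac\gamma\eta=\frac{N_0}{W_{00}},\qquad \rho_0=\frac{\gamma}{|V_0-\Sigma_0(E+i\eta)|^2}\le\frac1\gamma .
\end{equation}
Part 3 of Fact \ref{fact:borel} gives the following principle.
\begin{itemize}
\item[($*$)] If a random Borel set of energies is defined in terms of $\Sigma_0$ and is almost surely Lebesgue null, then it is almost surely $\mu$-null.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:pp}]
Integrating \eqref{eq:gamma} over $V_0$ gives
\[
\eta\sum_y\E[W_{0y}]=\E[\rho_0]\le\pi\|\varphi\|_\infty .
\]
Suppose that $N_0^+<\infty$ almost surely at some regular energy. By Lemmas \ref{le:pair} and \ref{le:screen}, the lower limit of the left-hand side as $\eta\downarrow0$ is at least $\frac{c_K}{16}\sum_{y\in\mathcal Y}1/y=\infty$. This is a contradiction. By Lemma \ref{le:01}, $N_0^+=\infty$ almost surely at every regular energy.

In view of \eqref{eq:gamma}, the set $\mathcal S=\{E:\limsup_{\eta\downarrow0}\gamma/\eta<\infty\}$ is almost surely Lebesgue null. So $\mu(\mathcal S)=0$ by ($*$). If $E$ is an atom of $\mu$, then $\gamma\le1/\rho_0\le\eta/\mu(\{E\})$, and hence $E\in\mathcal S$. Thus $\mu$ has no atoms. By stationarity, the same is true for the spectral measure of every $\delta_x$, and $H$ has no eigenvalues.
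\end{proof}

\subsection{Application to Cauchy potentials}

\begin{proof}[Proof of Theorems \ref{thm:G} and \ref{thm:S}]
The bounds \eqref{eq:main} were proved in Section \ref{sec:ldos}. By Lemma \ref{le:blocks}, $\E[\rho_0]\ge m$ on $[-E_0,E_0]$ for all $\eta\le1$, and $E_0$ is arbitrary. Hence the measure $\E[\mu]$ charges every open interval. By ergodicity, the spectrum is almost surely $\R$.

Fix a regular $E$ with $|E|\le E_0$. For $\eta\le1$, we have $\log N_0(1)\le\log N_0(\eta)\le2\log(1/\eta)$, and the left-hand side is integrable. Fatou's lemma, \eqref{eq:main}, and Lemma \ref{le:01} give, almost surely,
\begin{equation}\label{eq:beta}
\underline\beta_0\le1-c\quad\text{for both types},\qquad\overline\beta_0\ge c\quad\text{for type (G)}.
\end{equation}
The first inequality implies $\liminf_{\eta\downarrow0}\rho_0=0$. By Fact \ref{fact:borel}, $\mu$ is almost surely singular, and so is the spectral measure of every $\delta_x$. Together with Theorem \ref{thm:pp}, this shows that the spectrum is purely singular continuous.

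We turn to the dimensions. By \eqref{eq:gamma}, the bounds \eqref{eq:beta} also hold for the lower and upper growth exponents of $\gamma/\eta$. By ($*$), they then hold almost surely for $\mu$-almost every $E\in[-E_0,E_0]$. The same is true for the conclusion of Lemma \ref{le:herglotz}, applied to $\Sigma_0$.

Since $\mu$ is singular, $\rho_0\to\infty$ at $\mu$-almost every $E$, and therefore $\Sigma_0(E+i0)=V_0$ there. Now \eqref{eq:gamma} and Lemma \ref{le:herglotz} give, for $\eta=2^{-k}$ and all large $k$,
\begin{equation}\label{eq:dual}
\frac1{225k^4}\cdot\frac\eta\gamma\le\eta\rho_0\le\frac\eta\gamma .
\end{equation}

Let $\underline d(E)$ and $\overline d(E)$ be the lower and upper limits of $\log\mu([E-r,E+r])/\log r$ as $r\downarrow0$. For type (G), the bound $\mu([E-\eta,E+\eta])\le2\eta\rho_0$ and the upper bound in \eqref{eq:dual} yield $\overline d(E)\ge c$.

For either type, suppose that $\underline d(E)>s$ for some $s\in(1-c,1)$. Then $\mu([E-r,E+r])\le Cr^s$ for all $r>0$. Integrating the Poisson kernel gives $\eta\rho_0\le C'\eta^s$. By the lower bound in \eqref{eq:dual}, the lower growth exponent of $\gamma/\eta$ is at least $s$, which is a contradiction. Hence $\underline d(E)\le1-c$.

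Finally, we use the following standard facts \cite[Chapter 10]{Fa}. A finite measure with $\underline d\le1-c$ almost everywhere is carried by a set of Hausdorff dimension at most $1-c$. A finite measure with $\overline d\ge c$ almost everywhere vanishes on all Borel sets of packing dimension less than $c$. This completes the proof.
\end{proof}

\appendix
\section{Facts about resolvents}\label{sec:facts}

\begin{lemma}[Self-adjointness]\label{le:sa}
Almost surely, $H$ is essentially self-adjoint on the finitely supported vectors. Its restrictions $H_\Lambda$ to finite intervals, extended by zero, converge to $H$ in the strong resolvent sense as $\Lambda\uparrow\Z$.
\end{lemma}

\begin{proof}
By \eqref{eq:U}, $H\delta_x\in\ell^2$ for all $x$, almost surely. Let $P$ be the projection onto the orthogonal complement of the vectors $(H-i)\delta_x$, $x\in\Z$. Then
\[
P1_\Lambda=-P1_{\Lambda^c}T1_\Lambda(H_\Lambda-i)^{-1}.
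\]
Taking Hilbert--Schmidt norms and using stationarity gives
\[
|\Lambda|\,\E[P_{00}]\le\sum_{x\in\Lambda,\,y\notin\Lambda}\E[T_{xy}^2]=o(|\Lambda|).
\]
Hence $P=0$ almost surely. Since $H$ is real, both deficiency spaces are trivial. Finally, $H_\Lambda\to H$ pointwise on a core, which implies strong resolvent convergence \cite[Theorem VIII.25]{RS}.
\end{proof}

\begin{fact}[Borel transforms; see \cite{AW15,SW}]\label{fact:borel}
\leavevmode
\begin{enumerate}
\item The Borel transform $\int(x-z)^{-1}\nu(dx)$ of a non-zero finite signed measure $\nu$ has a finite, non-zero limit at $z=E+i0$ for Lebesgue-almost every $E$.
\item For positive $\nu$, the imaginary part of this limit, divided by $\pi$, is the density of the absolutely continuous part of $\nu$. The imaginary part tends to infinity at almost every $E$ with respect to the singular part of $\nu$.
\item Let $H$ be self-adjoint, and let $\mu^v$ be the spectral measure of $\delta_0$ for $H+v\delta_0\delta_0^{\top}$. Then $\int_\R\mu^v(S)\,dv$ equals the Lebesgue measure of $S$ for every Borel set $S$.
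\end{enumerate}
\end{fact}

\begin{lemma}[Approach to the boundary value]\label{le:herglotz}
Let $\Sigma$ map the upper half-plane holomorphically into itself. For Lebesgue-almost every $E$ and all sufficiently large $k$,
\[
|\Sigma(E+i0)-\Sigma(E+i2^{-k})|\le15k^2\im\Sigma(E+i2^{-k}).
\]
\end{lemma}

\begin{proof}
Let $\eta=2^{-k}$ and $t=k^2$. Fix $x\in\R$ and write $\Sigma(x+i\eta)=a+ib$. The harmonic function
\[
h=\re\frac{itb}{\Sigma-a+itb}
\]
takes values in $[0,1]$ and equals $t/(1+t)$ at $x+i\eta$. It is at most $\frac12$ wherever $|\Sigma-a|\ge2tb$. By the Poisson formula for $1-h$, the set of $E\in[x-\eta,x+\eta]$ with $|\Sigma(E+i0)-a|\ge2tb$ has measure at most $4\pi\eta/t$.

For every $E$ in this interval, the Schwarz--Pick lemma gives $|\Sigma(E+i\eta)-a-ib|\le2b$ and $\im\Sigma(E+i\eta)\ge b/3$. So the claimed inequality fails on a fraction of at most $2\pi/k^2$ of every interval of length $2\eta$. The Borel--Cantelli lemma concludes the proof.
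\end{proof}

\end{document}
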